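\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}

\title{Bruhat intervals, alignments and unimodality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that Bruhat intervals of the symmetric group are not rank unimodal in general. Their rank numbers can have any number of peaks, separated by arbitrarily deep valleys. This disproves a log-concavity conjecture of Brenti. We extend the result to closures of cells in the totally nonnegative flag variety, and we translate it in terms of alignments of permutations. We also prove it for the face numbers of positroid polytopes, which answers a question of Ferroni and Schr\"oter on matroid polytopes.
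\end{abstract}

\section{Introduction}

We study the distribution of the number of inversions $\ell(w)$ on an interval of the Bruhat order. These intervals occur in Postnikov's poset of totally positive Grassmann cells \cite{po}, where inversions become the alignments of \cite{wi,co}. Our aim is to decide whether the distribution is always unimodal. We say that a sequence $(f_d)$ has \emph{$r$ peaks of ratio $K$} if there are indices $p_1<d_1<p_2<\cdots<d_{r-1}<p_r$ such that $f_{p_i}>Kf_{d_j}$ for all $i$ and $j$. We prove:

\begin{theorem}\label{main}
For all $r$ and $K$, there is a Bruhat interval $[u,v]$ of a symmetric group such that the numbers $f_d=|\{w\in[u,v]\ |\ \ell(w)=d\}|$ have $r$ peaks of ratio $K$.
\end{theorem}

The proof counts the faces of a cone. Take integers
$$
N\ge 3,\qquad k=N^2,\qquad k\le k'\le 2k,\qquad h=4N^3,\qquad m=2h,
$$
and let $A=\{tN,\,tN+1\ |\ 1\le t\le k\}$ and $B=\{tN\ |\ 1\le t\le k'\}$. For $x,y\in\R^m$, write $X_i=x_1+\cdots+x_i$ and $Y_j=y_1+\cdots+y_j$. Let $C$ be the cone of pairs $(x,y)$ with nonnegative coordinates such that
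\begin{equation}\label{cone}
X_m=Y_m,\qquad X_i\le Y_{i+h}\quad(i\in A),\qquad Y_j\le X_{j+h}\quad(j\in B).
\end{equation}
We write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$.

\begin{proposition}\label{interval}
The lattice of faces of $C$ is isomorphic to a Bruhat interval of $S_{2m}$.
\end{proposition}

\begin{proposition}\label{count}
Let $k'=\lfloor k\log_2(5/2)\rfloor$, let $F(z)$ count the faces of $C$ by codimension, and let
$$
G=(1+z)^{2m-2k}(1+4z+4z^2+z^3)^k,\qquad H=(1+z)^{2m+k'}.
$$
There is $c>0$ such that $\|F-G-H\|\le e^{-cN}G(1)$ for all large $N$.
\end{proposition}

The polynomials $G$ and $H$ have about the same total mass, concentrated at different places. This gives two peaks, and direct sums give more.\\

Brenti conjectured that every Bruhat interval of a Weyl group is rank log-concave \cite{br}. A log-concave sequence of positive numbers is unimodal, so Theorem \ref{main} disproves the conjecture, and even its weakening to unimodality. Since $S_n$ is a parabolic subgroup in types $B$ and $D$, both fail in every classical series.

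Earlier results concern intervals that start at the identity. Bj\"orner and Ekedahl \cite{be} proved that their rank numbers weakly increase up to the middle rank. Burrull, Gui and Hu \cite{bgh} proved an asymptotic log-concavity for dominant intervals of affine Weyl groups. Stanton \cite{st} found non-unimodal intervals in Young's lattice, which is a parabolic quotient of the Bruhat order. Our intervals do not start at the identity, and we do not settle that case for $S_n$.

Proposition \ref{interval} rests on the work of Tsukerman and Williams \cite{tw} on Bruhat interval polytopes, and on the toric case studied by Lee, Masuda and Park \cite{lmp}. The cones that we use are those of ladder determinantal varieties of $2\times2$ minors, whose relation with Schubert varieties is classical \cite{fu}. Polytopes with non-unimodal face numbers go back to Danzer, Bj\"orner and Lee, see \cite[Section 8.6]{zi}. One classical construction glues two polytopes whose peaks are at different places. Here a similar effect comes from two families of facets that almost never meet.\\

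The same method applies to two other families of posets from total positivity.

\begin{theorem}\label{flag}
For all $r$ and $K$, there is a cell of a totally nonnegative complete flag variety such that the numbers of cells of each dimension in its closure have $r$ peaks of ratio $K$.
\end{theorem}

\begin{theorem}\label{matroid}
For all $r$ and $K$, there is a positroid whose base polytope has face numbers with $r$ peaks of ratio $K$. It can be chosen to be a lattice path matroid.
\end{theorem}

Ferroni and Schr\"oter \cite{fs} asked whether the face numbers of matroid base polytopes are unimodal, or even log-concave. Theorem \ref{matroid} answers both questions negatively.\\

Section 2 contains the definitions. Propositions \ref{interval} and \ref{count} are proved in Sections 3 and 4, and we deduce Theorem \ref{main} from them in Section 5. Section 6 gives the proof of Theorem \ref{flag}. In Section 7 we return to alignments and we prove Theorem \ref{matroid}.

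\section{Definitions}

For $w\in S_n$ and $1\le s,t<n$, let
$$
r_w(s,t)=|\{i\le s\ |\ w(i)>t\}|.
$$
The Bruhat order is defined by $u\le w$ if and only if $r_u\le r_w$. It is graded by $\ell$. A permutation covers $u$ if and only if it is obtained by exchanging two entries $u(a)<u(b)$ with $a<b$, such that no entry between them has an intermediate value. We use two standard facts, see \cite[Section 2.7]{bb}:
\begin{itemize}
\item every interval of length two has exactly two middle elements;
\item every interval is shellable, so any two of its maximal chains are joined by a sequence of maximal chains in which one element changes at each step.
\end{itemize}

\begin{definition}
A \emph{connected skew shape} of size $m$ is a set
$$
\Lambda=\{(i,j)\ |\ 1\le i\le m,\ \lambda_i\le j\le\mu_i\},
$$
where $\lambda$ and $\mu$ are weakly increasing sequences in $\{1,\ldots,m\}$ with $\lambda_1=1$, $\mu_m=m$ and $\lambda_{i+1}\le\mu_i$ for $i<m$. We denote by $C_\Lambda$ the cone in $\R^m\times\R^m$ generated by the vectors $(e_i,e_j)$ for $(i,j)\in\Lambda$.
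\end{definition}

The bipartite graph with edge set $\Lambda$ is connected. Hence $C_\Lambda$ has dimension $2m-1$.

All faces of polyhedra are nonempty in this paper. The apex of a cone and the cone itself are faces. An inequality is \emph{tight} on a face if it is an equality on that face. A face is determined by its tight inequalities, and its affine span is the solution set of the corresponding equations.

For example, if $m=2$, $\lambda=(1,1)$ and $\mu=(2,2)$, then $C_\Lambda$ is a cone over a square. Its faces are counted by $1+4z+4z^2+z^3$.

\begin{definition}
The \emph{mean} of a nonzero polynomial $P$ with nonnegative coefficients is $P'(1)/P(1)$.
\end{definition}

The mean of a product is the sum of the means.

\section{Bruhat intervals and skew shapes}

\subsection{The two permutations}

Fix a connected skew shape $\Lambda$ and let $n=2m$. We split $\{1,\ldots,n\}$ into positions $a_1<\cdots<a_m$ and $b_1<\cdots<b_m$ in such a way that
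$$
a_i<b_j\iff j\ge\lambda_i .
$$
We define $u\in S_n$ by the rules
$$
u(a_1)>\cdots>u(a_m),\qquad u(b_1)>\cdots>u(b_m),\qquad u(a_i)<u(b_j)\iff j\le\mu_i .
$$
Both steps can be done in a unique way, because $\lambda$ and $\mu$ are weakly increasing. Note that $a_1=1$, $b_m=n$, $u(b_1)=n$ and $u(a_m)=1$. We define $v\in S_n$ by
\begin{itemize}
\item $v(a_1)=u(b_1)$, and $v(a_i)=u(a_{i-1})$ for $i>1$;
\item $v(b_m)=u(a_m)$, and $v(b_j)=u(b_{j+1})$ for $j<m$.
\end{itemize}
Like $u$, it decreases along the $a_i$ and along the $b_j$. For $(i,j)\in\Lambda$, let $w_{ij}$ be $u$ with the entries in positions $a_i$ and $b_j$ exchanged.

For the example of Section 2, we get $u=2143$ and $v=4231$. The permutations $w_{ij}$ are $4123$, $3142$, $2413$ and $2341$.

\begin{lemma}\label{uv}
The permutations that cover $u$ are the $w_{ij}$, and they all satisfy $w_{ij}\le v$. Moreover $\ell(v)-\ell(u)=2m-1$.
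\end{lemma}

\noindent{\bf Proof.} The conditions $b_j<a_i$ and $u(b_j)<u(a_i)$ would give $\mu_i<j<\lambda_i$. So the non-inversions of $u$ are exactly the pairs $(a_i,b_j)$ with $(i,j)\in\Lambda$. As $u$ has no increasing subsequence of length three, each of them gives a cover.

Fix $1\le s,t<n$. Let $i$ (resp.\ $j$) be the number of positions $a$ (resp.\ $b$) that are at most $s$. Let $i'$ (resp.\ $j'$) be the number of values $u(a)$ (resp.\ $u(b)$) that exceed $t$. Then $i,j'\ge1$ and $i',j<m$, and
$$
r_u(s,t)=\min(i,i')+\min(j,j'),\qquad r_v(s,t)=\min(i,i'+1)+\min(j,j'-1).
$$
Therefore
\begin{equation}\label{diff}
r_v(s,t)-r_u(s,t)=\mathbf 1_{i>i'}-\mathbf 1_{j\ge j'} .
\end{equation}
Suppose that $i\le i'$ and $j\ge j'$. Then $b_j\le s<a_{i+1}$, so $j+1\le\lambda_{i+1}\le\mu_i$. It follows that $u(b_{j+1})>u(a_i)>t$, which contradicts $j\ge j'$. So \eqref{diff} is never negative.

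For $(p,q)\in\Lambda$, the difference $r_{w_{pq}}-r_u$ is the indicator function of the rectangle $a_p\le s<b_q$, $u(a_p)\le t<u(b_q)$. On this rectangle $i\ge p>i'$ and $j<q\le j'$, so \eqref{diff} equals $1$. This proves that $w_{pq}\le v$.

We now count the non-inversions of $v$. If $b_j<a_i$, then $i>1$ and $j+1\le\lambda_i\le\mu_{i-1}$, so $v(b_j)>v(a_i)$. A pair $a_i<b_j$ is a non-inversion if and only if $i>1$ and $\lambda_i\le j\le\mu_{i-1}-1$. Hence
$$
\ell(v)-\ell(u)=\sum_{i=1}^m(\mu_i-\lambda_i+1)-\sum_{i=2}^m(\mu_{i-1}-\lambda_i)=m+\mu_m-\lambda_1=2m-1.
$$
\qed

\subsection{Link with cones}

Let $Q$ be the convex hull of the points $(w(1),\ldots,w(n))$ for $w\in[u,v]$. All these points are vertices of $Q$, since they are vertices of the permutohedron. We need the following result \cite[Theorem 4.1]{tw}: \emph{the vertex set of any face of $Q$ is a subinterval of $[u,v]$.}

\begin{lemma}\label{lattice}
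The interval $[u,v]$ is isomorphic to the lattice of faces of $C_\Lambda$.
\end{lemma}

\noindent{\bf Proof.} Let $T$ be the cone generated by $Q-u$. Its faces correspond to the faces of $Q$ that contain $u$. These are the convex hulls of the intervals $[u,w]$, for $w$ in some subset $S$ of $[u,v]$. The poset $S$ is thus isomorphic to the lattice of faces of $T$.

The vector $w_{ij}-u$ is a positive multiple of $e_{a_i}-e_{b_j}$, and it lies in $T$ by Lemma \ref{uv}. These vectors span the hyperplane where the sum of the coordinates is zero, so $T$ has dimension $2m-1$. By Lemma \ref{uv} again, the maximal chains of $S$ are maximal chains of $[u,v]$.

Intervals of length two have exactly two middle elements, both in $S$ and in $[u,v]$. So if a maximal chain lies in $S$, then so does any maximal chain of $[u,v]$ that differs from it in one element. By shellability, $S=[u,v]$. This step is also contained in \cite{lmp}.

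The extreme rays of $T$ now correspond to the permutations that cover $u$. So $T$ is generated by the vectors $e_{a_i}-e_{b_j}$ with $(i,j)\in\Lambda$. Changing the sign of the coordinates $b_j$ identifies $T$ with $C_\Lambda$. \qed\\

\noindent{\bf Proof of Proposition \ref{interval}.} The vector $(e_i,e_j)$ satisfies \eqref{cone} if and only if $\lambda_i\le j\le\mu_i$, where
\begin{align*}
\lambda_i&=\max\big(\{1\}\cup\{q+1\ |\ q\in B,\ q+h<i\}\big),\\
\mu_i&=\min\big(\{m\}\cup\{p+h\ |\ p\in A,\ p\ge i\}\big).
\end{align*}
The elements of $A$ and $B$ are at most $h/2$. So $\lambda_i\le h<\mu_{i'}$ for all $i$ and $i'$, and these sequences define a connected skew shape $\Lambda$ with $C_\Lambda\subseteq C$.

Conversely let $(x,y)\in C$. For $0\le\theta<X_m$, let $i(\theta)$ and $j(\theta)$ be the smallest indices such that $X_i>\theta$ and $Y_j>\theta$. The partial sums of $(e_{i(\theta)},e_{j(\theta)})$ are $\mathbf 1_{X_i>\theta}$ and $\mathbf 1_{Y_j>\theta}$, so this vector satisfies \eqref{cone}. Its integral over $\theta$ is $(x,y)$. Therefore $C=C_\Lambda$, and Lemma \ref{lattice} applies. \qed

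\section{Counting faces}

We say that the inequalities of \eqref{cone} indexed by $A$ (resp.\ $B$) have \emph{type} $A$ (resp.\ $B$). The two types almost exclude each other.

\begin{lemma}\label{exclude}
If inequalities of both types are tight on a face of $C$, then $x_i=y_i=0$ on this face for all $h/2<i\le h$.
\end{lemma}

\noindent{\bf Proof.} Suppose that $X_i=Y_{i+h}$ and $Y_j=X_{j+h}$ with $i,j\le h/2$. Then
$$
X_i\le X_{h/2}\le X_h\le X_{j+h}=Y_j\le Y_{h/2}\le Y_h\le Y_{i+h}=X_i .
$$
So all these numbers are equal. \qed\\

We now describe the faces on which only one type is tight. For $1\le t\le k$, let $\delta_t=Y_{tN+h}-X_{tN}$. We call $x_{tN+1}$ and $y_{tN+1+h}$ \emph{special} coordinates. Their nonnegativity, together with the two inequalities of type $A$ indexed by $tN$ and $tN+1$, says that $(\delta_t,x_{tN+1},y_{tN+1+h})$ lies in
$$
\Sigma=\{(\delta,\xi,\eta)\in\R_{\ge0}^3\ |\ \xi\le\delta+\eta\}.
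$$
This is a cone over a square.

An \emph{$A$-pattern} consists of
\begin{itemize}
\item a face of $\Sigma$ for each $1\le t\le k$;
\item a label \emph{zero} or \emph{free} for each of the $2m-2k$ other coordinates.
\end{itemize}
Its \emph{weight} is the number of labels zero plus the sum of the codimensions of the chosen faces. A \emph{$B$-pattern} gives a label zero or free to each of the $2m$ coordinates and to each of the $k'$ differences $X_{j+h}-Y_j$, $j\in B$. Its weight is the number of labels zero. The generating functions of $A$-patterns and $B$-patterns by weight are $G$ and $H$.

A face of $C$ on which no inequality of type $B$ is tight has an $A$-pattern, which records its tight inequalities. Distinct faces have distinct patterns. The same holds with $A$ and $B$ exchanged.

For $0\le t<m/N$, let $W_t=\{tN+2,\ldots,(t+1)N\}$. These windows contain no index of a special coordinate. A pattern is \emph{good} if each window contains the index of a free $x_i$ and the index of a free $y_j$.

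\begin{lemma}\label{good}
Every good $A$-pattern is the pattern of a face of $C$ on which no inequality of type $B$ is tight. The codimension of this face is the weight of the pattern. The same holds with $A$ and $B$ exchanged.
\end{lemma}

\noindent{\bf Proof.} We construct a point of $C$ with the required tight inequalities. Choose a point in the relative interior of each of the $k$ faces of $\Sigma$. This gives values to the special coordinates and a target value for each $\delta_t$. Set the other coordinates to $0$ or $1$, according to whether they are zero or free. Then proceed in three steps.
\begin{itemize}
\item For $t=1,\ldots,k$ in this order, bring $\delta_t$ to its target. To decrease it, increase a free $x_i$ with $i\in W_{t-1}$. To increase it, increase a free $y_j$ with $j\in W_{t-1+h/N}$. This does not change $\delta_1,\ldots,\delta_{t-1}$.
\item Add the same large number to a free $x_i$ with $i\in W_0$ and to a free $y_j$ with $j\in W_{h/N-1}$. This does not change any $\delta_t$, and it makes all inequalities of type $B$ strict.
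\item Increase a free coordinate in the last window so that $X_m=Y_m$. These coordinates occur in no inequality of type $A$ or $B$.
\end{itemize}
The resulting point lies in the relative interior of the required face.

To find its codimension, choose one free $x_i$ in each of $W_0,\ldots,W_{k-1}$ and one in the last window. Replace these $k+1$ coordinates by the linear forms $\delta_1,\ldots,\delta_k$ and $X_m-Y_m$. This is a triangular change of coordinates. In the new coordinates, the equation $X_m=Y_m$, the equations of the $k$ faces of $\Sigma$ and the equations given by the labels zero involve disjoint sets of variables. So the codimensions add up to the weight.

For $B$-patterns, exchange $x$ and $y$, replace $k$ by $k'$, and replace $\Sigma$ by the half-line $\delta\ge0$, with no special coordinates. \qed\\

\noindent{\bf Proof of Proposition \ref{count}.} We write $F=F_A+F_B-F_0+F_*$. Here $F_A$ (resp.\ $F_B$) counts the faces with no tight inequality of type $B$ (resp.\ $A$), $F_0$ those with neither type, and $F_*$ those with both types.

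The proportion of patterns that are not good is at most $\varepsilon=(2m/N)2^{1-N}$. By Lemma \ref{good},
$$
\|F_A-G\|\le2\varepsilon G(1),\qquad\|F_B-H\|\le2\varepsilon H(1).
$$
A face is determined by its tight inequalities, so $F_0(1)\le4^m$. There are at most $4k$ inequalities of type $A$ or $B$, so Lemma \ref{exclude} gives $F_*(1)\le4^m2^{4k-h}$. Finally
\begin{equation}\label{mass}
G(1)=4^m(5/2)^k,\qquad H(1)\le G(1)<2H(1).
\end{equation}
As $k=N^2$ and $h=4N^3$, each of the four errors is at most $e^{-cN}G(1)/4$ for some $c>0$ and all large $N$. \qed

\section{Proof of Theorem \ref{main}}

The next lemma is used for all three theorems.

\begin{lemma}\label{humps}
Let $F$, $G$ and $H$ be polynomials with nonnegative coefficients that depend on $N$. Suppose that, for some $c>0$ and as $N\to\infty$,
\begin{itemize}
\item[(i)] $G$ and $H$ are products of $O(N^3)$ polynomials of degree at most $3$ with nonnegative coefficients;
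\item[(ii)] $cG(1)\le H(1)\le G(1)$;
\item[(iii)] the means of $G$ and $H$ differ by $\Delta\ge cN^2$;
\item[(iv)] $\|F-G-H\|\le e^{-cN}G(1)$.
\end{itemize}
Then for every $r\ge1$ there is $c'>0$ such that the coefficients of $F^r$ have $r+1$ peaks of ratio $e^{c'N}$ for all large $N$.
\end{lemma}

\noindent{\bf Proof.} The constants in this proof may depend on $r$. Let $M=G(1)^r$. The norm is submultiplicative, so
$$
\Big\|F^r-\sum_{j=0}^r\binom rjG^jH^{r-j}\Big\|=O(e^{-cN}M).
$$
By (ii), the total mass of $G^jH^{r-j}$ is between $c^rM$ and $M$. Its mean $\nu_j$ is an affine function of $j$ with slope $\pm\Delta$. By (i), after normalization it is the generating function of a sum of $O(N^3)$ independent random variables with values in $\{0,1,2,3\}$. By Hoeffding's inequality \cite{ho} and (iii), this sum is at distance at least $\Delta/4$ from $\nu_j$ with probability at most $2e^{-c_1N}$, where $0<c_1\le c$.

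The degree of $G^jH^{r-j}$ is $O(N^3)$. So $F^r$ has a coefficient at least $c_2M/N^3$ at distance less than $\Delta/4$ from each $\nu_j$, for some $c_2>0$. On the other hand, an integer nearest to $(\nu_j+\nu_{j+1})/2$ is at distance more than $\Delta/4$ from all the means. The coefficient of $F^r$ at this integer is $O(e^{-c_1N}M)$. Any $c'<c_1$ works. \qed\\

We apply the lemma to the polynomials of Proposition \ref{count}. Condition (i) is clear and (ii) is \eqref{mass}. The means of $G$ and $H$ are $m+k/2$ and $m+k'/2$. Since $\log_2(5/2)>1.3$, condition (iii) holds. Condition (iv) is the proposition itself.

By Proposition \ref{interval}, $F$ lists the rank numbers of an interval $[u,v]$ of $S_{2m}$, from the top down. The direct sums of $r$ copies of $u$ and of $v$ bound an interval of $S_{2mr}$ that is isomorphic to $[u,v]^r$. Its rank numbers are the coefficients of $F^r$. This proves Theorem \ref{main}. \qed\\

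Since $2m=16N^3$, the proof shows that for fixed $r$ the ratio can be as large as $\exp(cn^{1/3})$ in $S_n$, for some $c>0$ and all large $n$.

The section $X_m=1$ of $C$ is the order polytope \cite{sta} of a poset that is the union of two chains. So the face numbers of order polytopes need not be unimodal either, even in width two.

\section{Generalization for cells of the flag variety}

The totally nonnegative part of the variety of complete flags in $\R^n$ has one cell for each pair $u\le v$ in $S_n$. This cell has dimension $\ell(v)-\ell(u)$, and its closure is the union of the cells indexed by the pairs $(w,w')$ with $u\le w\le w'\le v$ \cite{ri}.\\

\noindent{\bf Proof of Theorem \ref{flag}.} We now take $k'=\lfloor k\log_3(35/9)\rfloor$, which lies between $1.2k$ and $2k$ for large $N$. Let $[u,v]$ be the interval given by Proposition \ref{interval}. The cells in the closure of the cell $(u,v)$ are counted by
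$$
F(z)=\sum_{\phi\subseteq\psi}z^{\dim\psi-\dim\phi},
$$
where the sum is over pairs of faces of $C$. The same sum is $2+z$ for a half-line, and $10+16z+8z^2+z^3$ for $\Sigma$. So the nested pairs of $A$-patterns and of $B$-patterns, counted by the difference of their weights, have generating functions
$$
G=(2+z)^{2m-2k}(10+16z+8z^2+z^3)^k,\qquad H=(2+z)^{2m+k'}.
$$
We have $G(1)=9^m(35/9)^k$ and $H(1)\le G(1)<3H(1)$. The means are $(2m+k)/3$ and $(2m+k')/3$. This gives conditions (i), (ii) and (iii) of Lemma \ref{humps}.

For (iv), we sort the pairs by the types of the inequalities that are tight on $\phi$. Those that are tight on $\psi$ are among them. In a nested pair of patterns, if the one with more equalities is good, then both are good. By Lemma \ref{good} they then come from a pair of faces $\phi\subseteq\psi$ with the right dimensions. In a uniformly random nested pair, the non-special coordinates are independent, and each is free in both patterns with probability $1/3$. So the proportion of pairs that are not good is at most $(2m/N)(2/3)^{N-1}$.

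Each inequality is tight on both faces, on $\phi$ only, or on neither. Hence at most $9^m$ pairs have neither type tight on $\phi$. By Lemma \ref{exclude}, at most $9^m(2/3)^h3^{4k}$ pairs have both. Condition (iv) follows as in the proof of Proposition \ref{count}. The direct sum of $r$ copies gives a cell whose closure is counted by $F^r$, and Lemma \ref{humps} ends the proof. \qed

\section{Link with alignments and positroids}

\subsection{Alignments}

The cells of the totally nonnegative Grassmannian are indexed by decorated permutations, and the codimension of a cell is the number of alignments \cite{po,wi}. We use the description of \cite{co}. Draw an arc from $i$ to $\sigma(i)$, above a line if $i\le\sigma(i)$ and below it otherwise. An alignment is a pair of arcs that are nested on the same side, or that lie on opposite sides and have disjoint supports.

For $w\in S_n$, define $\tilde w\in S_{2n}$ by $\tilde w(i)=n+w(i)$ and $\tilde w(n+i)=i$ for $1\le i\le n$. It has $n$ weak exceedances. All its arcs contain $n$ in their support, the lower arcs are never nested, and two upper arcs are nested exactly when they come from an inversion of $w$. So $\tilde w$ has $\ell(w)$ alignments. By Corteel's relation between crossings and alignments \cite{co}, it has $n(n-1)-\ell(w)$ crossings.

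The closure order on the cells is the reverse of the Bruhat order on bounded affine permutations \cite{kls}. The bounded affine permutation of $\tilde w$ is the shift by $n$ composed with $w$, where $S_n$ is seen as a parabolic subgroup of the affine symmetric group of period $2n$. So $w\mapsto\tilde w$ sends each Bruhat interval of $S_n$ onto an interval of the poset of cells. Theorem \ref{main} now gives:

\begin{corollary}
For all $r$ and $K$, there is an interval of Postnikov's poset of cells on which the distribution of the alignments, and that of the crossings, has $r$ peaks of ratio $K$.
\end{corollary}

\subsection{Positroid polytopes}

The bases of a lattice path matroid are the $0/1$ vectors of given length and sum whose partial sums lie between given bounds \cite{bmn}. These matroids are positroids \cite{oh}, and they are closed under direct sums. The base polytope of a direct sum is the product of the base polytopes.\\

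\noindent{\bf Proof of Theorem \ref{matroid}.} Let $N$ be a large multiple of $5$. In this proof we set
$$
k=N^2,\quad k'=\lfloor k\log_2(20/9)\rfloor,\quad h=100N^3,\quad n=2h,\quad n_t=h-tN .
$$
Let $P$ be the set of $x\in[0,1]^n$ such that $X_n=h$ and
\begin{itemize}
\item (type $A$) $X_{n_t}\le\frac35n_t$ and $X_{n_t+2}\le\frac35n_t+1$ for $1\le t\le k$;
\item (type $B$) $X_n-X_{n-n_t}\le\frac35n_t$ for $1\le t\le k'$.
\end{itemize}
These are integer bounds on sums of consecutive coordinates, so the system is totally unimodular. Hence $P$ is the base polytope of a lattice path matroid. It is nonempty by the construction below.

The two types bound the sums of disjoint sets of coordinates, and $n_t\ge0.98h$. If both types were tight at a point, then $X_n$ would be at least $1.17h$. So this never happens.

Let $\delta_t=\frac35n_t-X_{n_t}$, and call $x_{n_t+1}$ and $x_{n_t+2}$ special for $t\le k$. Their bounds and the two inequalities of type $A$ with index $t$ say that $(\delta_t,x_{n_t+1},x_{n_t+2})$ lies in
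$$
\Sigma'=\{(\delta,\xi,\eta)\ |\ 0\le\xi,\eta\le1,\ \delta\ge0,\ \delta\ge\xi+\eta-1\}.
$$
This polyhedron has $6$ facets, $9$ edges and $4$ vertices. An $A$-pattern is now a face of $\Sigma'$ for each $t\le k$, and a label $0$, $1$ or free for each other coordinate. A $B$-pattern labels every coordinate in this way, and says which inequalities of type $B$ are tight. With weights defined as before, the generating functions are
$$
G=(1+2z)^{n-2k}(1+6z+9z^2+4z^3)^k,\qquad H=(1+2z)^n(1+z)^{k'}.
$$
We have $G(1)=3^n(20/9)^k$ and $H(1)\le G(1)<2H(1)$. The means are $\frac23n+\frac7{15}k$ and $\frac23n+\frac12k'$, and they differ by at least $k/30$. This gives conditions (i), (ii) and (iii) of Lemma \ref{humps}.

Cut the coordinates into blocks of $N$ consecutive ones. Call a pattern good if every block has at most $0.35N$ labels $0$ and at most $0.35N$ labels $1$. By Hoeffding's inequality, the proportion of patterns that are not good is exponentially small in $N$. A block has at most two special coordinates. So in a good pattern, whatever their values, the free coordinates can be chosen in $(0,1)$ to give the block any sum between $0.37N$ and $0.63N$.

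Take a good $A$-pattern. In the relative interior of each chosen face of $\Sigma'$, pick a point with $\delta\le2$. This fixes the special coordinates and the numbers $X_{n_t}$. We obtain these values of $X_{n_t}$ by giving suitable sums $0.6N+O(1)$ to the blocks up to position $n_1$. We then give equal sums to the remaining blocks, so that $X_n=h$. These sums are $0.4N+O(1)$, so all inequalities of type $B$ are strict. The pattern therefore comes from a face of $P$.

Every block has a free coordinate. As in Lemma \ref{good}, we can replace $k+1$ of them by $\delta_1,\ldots,\delta_k$ and $X_n$, so the codimension of the face is the weight of the pattern. Good $B$-patterns are treated in the same way, reading the coordinates from right to left.

Let $F$ count the faces of $P$ by codimension. At most $3^n$ faces have neither type tight, and none has both. Condition (iv) follows as in the proof of Proposition \ref{count}. The faces of $P^r$ are counted by $F^r$, and Lemma \ref{humps} ends the proof. \qed

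\section{Conclusion}

Our construction leaves the following questions open:
\begin{itemize}
\item Are the intervals $[e,w]$ of $S_n$ rank unimodal, or even rank log-concave? Their rank numbers are the Betti numbers of the Schubert varieties of the complete flag variety.
\item Does Theorem \ref{flag} hold for the Grassmannian? The closure of a positroid cell has in general more cells than its polytope has faces, so Theorem \ref{matroid} does not decide this.
\item Our examples are very large. What is the smallest $n$ such that $S_n$ has an interval that is not rank unimodal?
\end{itemize}

\end{document}
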